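\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\sg}{\mathsf s}
\newcommand{\LL}{\mathsf L}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Hypothesis}
\numberwithin{equation}{section}

\title{Precise Arrhenius law for semi-infinite forms:\\
The Witten Laplacian of Floer theory\\ and its Barannikov complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Witten Laplacian of the Hamiltonian action on the loop space of a torus, with its $L^2$ metric, is constructed as a self-adjoint operator on semi-infinite forms. The exponential rates of its small eigenvalues are given by the bar code of the action, and their prefactors are computed in the non degenerate case. The same results hold, in every degree, for fields of sine-Gordon type in dimension one and two.
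\end{abstract}

\section{Introduction and main statements}

\subsection{Presentation}

A field $x$ which relaxes at temperature $h>0$ in an energy landscape $f$ is described, at least formally, by the equation
\begin{equation}\label{eq.spde}
dx=-2\nabla f(x)\,ds+\sqrt{2h}\,dW .
\end{equation}
Up to a conjugation and a factor $-h$, its generator is the part of degree zero of the Witten Laplacian
\begin{equation}\label{eq.witten}
\Delta_{f,h}=(d_{f,h}+d_{f,h}^*)^2,\qquad d_{f,h}=e^{-f/h}(hd)e^{f/h}=hd+df\wedge .
\end{equation}
When the configuration space has finite dimension, the low spectrum of \eqref{eq.witten} is well understood. For a Morse function there is one exponentially small eigenvalue per critical point \cite{Wit,HeSj}. In degree zero these eigenvalues obey the Eyring--Kramers formula \cite{BGK,HKN}. Le~Peutrec, Nier and Viterbo \cite{LNV1} obtained this formula in all degrees, and found that it is governed by Barannikov's normal form \cite{Bar} of the Morse complex. In \cite{LNV2} they identified the exponential rates with the lengths of the bars of $f$, assuming only that $f$ has finitely many critical values.

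Witten's article was written with quantum field theory in view, and its best known sequel is infinite dimensional. Floer \cite{Flo} applied it to the action
\begin{equation}\label{eq.action}
f(x)=\int_0^1\Big(\tfrac12\langle -J\dot x,x\rangle-H(t,x)\Big)dt
\end{equation}
on a loop space, where all critical points have infinite index and coindex. He kept the complex of instantons and dispensed with the operator. In the heuristic picture \cite{Ati,Wit2}, \eqref{eq.witten} is the Hamiltonian of a two dimensional supersymmetric field theory, it acts on forms of semi-infinite degree, and Floer homology is its space of ground states. Barannikov's normal form has meanwhile become a basic invariant of Floer theory \cite{PoSh,UsZh}. This raises two questions. Does the operator exist? Does the Barannikov complex of the action govern its tunnel effect? We answer both positively when the target is flat.

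Earlier work in infinite dimension follows two lines. Jaffe, Lesniewski and Weitsman \cite{JLW1,JLW2} constructed the supercharges of the Wess--Zumino models on a circle and computed their index; see also \cite{Ara}, and \cite{Aid} for tunneling in a bosonic model. In degree zero, Eyring--Kramers formulas are known for the stochastic Allen--Cahn equation \cite{Brt,BeGe,BDW,BrDG}. We know of no earlier asymptotic formula for exponentially small eigenvalues in infinite dimension, either on forms of positive degree or for a strongly indefinite functional.

The capacities used in degree zero are not available here, and the Agmon and WKB estimates of \cite{LNV1} are not uniform in the dimension. For \eqref{eq.action} the fields are distributions, so that the potential must be renormalized. Finally, the error produced by a frequency cutoff is far larger than the eigenvalues to be computed. The solution rests on two observations.

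1) When $f$ varies in the direction $W$, the \emph{logarithm} of a non zero eigenvalue varies at the rate $\frac2h(\langle W\rangle_\eta-\langle W\rangle_\omega)$, where $\eta$ and $\omega$ are the two eigenforms paired by $d_{f,h}$. This is the variation formula of Ray and Singer \cite{RaSi}, read one eigenvalue at a time. It turns polynomial a priori estimates into relative estimates on exponentially small quantities.

2) Wick ordering makes the truncated potentials a martingale, as in \cite{Nel}. The contribution of one dyadic shell of frequencies is therefore a Gaussian divergence, and its mean value in a state of low energy is estimated by one integration by parts.

The shells can thus be removed one by one, with summable relative errors, until a finite dimensional problem remains. No instanton is ever constructed in infinite dimension.

\subsection{Assumptions and results}

Let $\Sigma=\R^\nu/\Z^\nu$, $\T^r=\R^r/\Z^r$, $\mathbb V=\T^r\times\R^{r'}$ and $L^2=L^2(\Sigma;\R^{r+r'})$.

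\begin{assumption}\label{hyp.1}
The operator $A$ on $L^2$ is a symmetric elliptic differential operator of order at least $\nu$, with constant real coefficients. Its kernel consists of the constant functions with values in $\R^r\times\{0\}$. The real function $U(t,\xi)$ is smooth on $\Sigma\times\mathbb V$, and of Schwartz class in the variables $\R^{r'}$.
\end{assumption}

The configuration space is $X=L^2/\Z^r$, with its flat metric, and
\[
f=q+V,\qquad q(x)=\tfrac12\langle Ax,x\rangle,\qquad V(x)=\int_\Sigma U(t,x(t))\,dt .
\]
There are two main examples.
\begin{itemize}
\item For $\nu=1$, $\mathbb V=\T^{2n}$, $A=-J\partial_t$ and $U=-H$, with $H$ any smooth Hamiltonian, $f$ is the action \eqref{eq.action} on contractible loops. Its critical points are the $1$-periodic orbits and its gradient flow is Floer's equation. Adding a constant matrix to $A$ covers $\R^{2n}$ and $T^*\T^n$.
\item For $\nu\in\{1,2\}$, $\mathbb V=\T^r$ and $A=-\nabla_t^2$, equation \eqref{eq.spde} is of sine-Gordon type.
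\end{itemize}

Choose a real orthonormal basis with $Ae_i=a_ie_i$ and write $x=\sum x_ie_i$. For $j\geq1$ set $P_j=1_{[-2^j,2^j]}(A)$ and $X_j=P_jX$, and let $n_j$ be the number of $a_i$ in $[-2^j,0)$. The range of $\Pi_j=P_j-P_{j-1}$ is called the $j$-th \emph{shell}.

For $a_i\neq0$, the Witten Laplacian of $a_ix_i^2/2$ on $\R$ has a one dimensional kernel. It is spanned by $\omega_i=(|a_i|/\pi h)^{1/4}e^{-|a_i|x_i^2/2h}$, multiplied by $dx_i$ when $a_i<0$. Multiplication on the right by the $\omega_i$ of the $j$-th shell embeds isometrically the $L^2$ forms of degree $n_{j-1}+p$ on $X_{j-1}$ into those of degree $n_j+p$ on $X_j$. The completion of the union is the space $\mathcal H^{(p)}$ of \emph{semi-infinite forms} of degree $p\in\Z$, and $\mathcal H=\bigoplus_p\mathcal H^{(p)}$ is the usual Fock space. The differentials $d_{q,h}$ define an operator $Q_0$ on $\mathcal H$. The operator $D_0=Q_0+Q_0^*$ is self-adjoint with compact resolvent, since its square is a sum of harmonic oscillators whose frequencies tend to infinity.

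For the Gaussian measure $\prod|\omega_i|^2dx_i$, the vector $P_jx(t)$ has covariance $hc_j$, where
\[
c_j=\sum_{0<|a_i|\leq2^j}\frac{e_i(t)e_i(t)^T}{2|a_i|}
\]
does not depend on $t$. Let $m$ be the variable dual to $\xi$, with characters $e^{im\cdot\xi}$. The Wick ordered potential $U_j$ is the image of $U$ by the Fourier multiplier
\[
1_{\{|m|\leq h^{-1/4}\}}\;e^{\frac h2c_jm\cdot m}.
\]
The first factor discards harmonics too high to be renormalized. It has no effect on a trigonometric polynomial when $h$ is small. We put
\[
V_j(x)=\int_\Sigma U_j(t,P_jx(t))\,dt,\qquad Q_j=Q_0+dV_j\wedge,\qquad D_j=Q_j+Q_j^* .
\]

\begin{theorem}\label{th.exist}
Assume Hypothesis~\ref{hyp.1}. For $h$ small enough, $D_j$ converges as $j\to\infty$, in the norm resolvent sense, to a self-adjoint operator $D$ with compact resolvent. On every eigenspace of $D^2$ one has $D=Q+Q^*$, where $Q$ has degree one and $Q^2=0$. The Witten Laplacian $\Delta_{f,h}:=D^2=\bigoplus_p\Delta^{(p)}_{f,h}$ satisfies $\dim\ker\Delta_{f,h}^{(p)}=\binom rp$.
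\end{theorem}

Let $\lambda_1^{(p)}(h)\leq\lambda_2^{(p)}(h)\leq\cdots$ be the non zero eigenvalues of $Q^*Q$ on $\mathcal H^{(p)}$, completed by $+\infty$ if necessary. The non zero spectrum of $\Delta_{f,h}^{(p)}$ consists of the $\lambda_k^{(p)}$ and the $\lambda_k^{(p-1)}$. Set $f_j=f|_{X_j}$, and let $\ell_k^{(p)}(f_j)$ be the length of its $k$-th longest finite bar of degree $p$, or $0$ if there is none (see Subsection~\ref{se.finite}).

\begin{theorem}\label{th.arrh}
Assume Hypothesis~\ref{hyp.1}. The limits $\ell_k^{(p)}=\lim_{j\to\infty}\ell_k^{(p+n_j)}(f_j)$ exist and, uniformly in $p\in\Z$ and $k\geq1$,
\[
\lim_{h\to0}-\frac h2\log\min\big(\lambda_k^{(p)}(h),1\big)=\ell_k^{(p)} .
\]
\end{theorem}

No assumption on the critical points is made in this statement. One is needed for the prefactors. For a solution $\gamma$ of $A\gamma+\partial_\xi U(t,\gamma)=0$, let $M_\gamma$ be the multiplication by $\partial_\xi^2U(t,\gamma(t))$.

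\begin{assumption}\label{hyp.2}
For every critical point $\gamma$ the operator $A+M_\gamma$ is invertible, and distinct critical points have distinct values.
\end{assumption}

The set $\mathcal U$ of critical points is then finite. We show in Section~\ref{se.barann} that the Barannikov complex of $f_j$, with degrees lowered by $n_j$, does not depend on $j$ when $j$ is large. This defines the \emph{Barannikov complex of $f$}. It gives a grading $\mathcal U=\bigsqcup_p\mathcal U^{(p)}$ and disjoint pairs $(\gamma',\gamma)\in\mathcal U^{(p+1)}\times\mathcal U^{(p)}$, with $f(\gamma')>f(\gamma)$ and $\partial_{\mathcal B}\gamma'=\kappa\gamma$. The constant $\kappa=\kappa(\gamma')\neq0$ is defined up to sign. The unpaired points are called homological. With $\varphi(t)=\sgn(t)\log|t|$, we also show that the limit
\begin{equation}\label{eq.theta}
\Theta(\gamma)=\lim_{j\to\infty}\Theta_j(\gamma),\qquad
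\Theta_j(\gamma)=\tr\Big[\varphi\big(P_j(A+M_\gamma)P_j\big)-\varphi(A)P_j-|A|^{-1}P_jM_\gamma P_j\Big]
\end{equation}
exists. The trace is taken on the range of $P_j$, and $\varphi(A)$ and $|A|^{-1}$ are set to zero on $\ker A$. The main result is the following.

\begin{theorem}\label{th.main}
Assume Hypotheses~\ref{hyp.1} and \ref{hyp.2}. There is $c>0$ such that, for $h$ small enough and every $p\in\Z$, the eigenvalues of $\Delta_{f,h}^{(p)}$ in $[0,ch]$, counted with multiplicity, can be labelled $\lambda_\gamma(h)$, $\gamma\in\mathcal U^{(p)}$, with the following properties.
\begin{enumerate}
\item If $\gamma$ is homological, then $\lambda_\gamma(h)=0$.
\item If $\partial_{\mathcal B}\gamma'=\kappa\gamma$, then
\begin{equation}\label{eq.main}
\lambda_{\gamma'}(h)=\lambda_\gamma(h)=\kappa^2\,\frac h\pi\;e^{\frac{\Theta(\gamma)-\Theta(\gamma')}2}\;e^{-2\frac{f(\gamma')-f(\gamma)}h}\,(1+o(1)).
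\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}\rm
For the action \eqref{eq.action}, the bar code used here is the finite dimensional model of the Floer bar code, in the manner of Conley and Zehnder \cite{CoZe}. Such models are compared with the complex of pseudoholomorphic cylinders in \cite{Vit,Hec}. That comparison is neither used nor reproved below. Theorem~\ref{th.arrh} says in particular that the gap above the supersymmetric ground states is $e^{-(2\beta+o(1))/h}$ when the boundary depth $\beta=\sup_p\ell_1^{(p)}$ is positive. Theorem~\ref{th.main} yields the Morse inequalities of \cite{CoZe} by Witten's argument. Curved targets and unbounded potentials $U$ are not covered.
\end{remark}

\begin{remark}\rm
The last term of \eqref{eq.theta} is the contribution of Wick ordering. For \eqref{eq.action} it cancels a logarithmic divergence. For instance, if $\mathbb V=\T^2$ and $M_\gamma=2\pi z\,\mathrm{Id}$ with $0<|z|<1$, the Weierstrass product gives
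\[
e^{\Theta(\gamma)/2}=|2\pi z|^{\sgn z}\,e^{-2c_Ez}\,\frac{\Gamma(1-z)}{\Gamma(1+z)},
\]
where $c_E$ is Euler's constant. The first factor is the one of \cite{LNV1}, and the others come from the non constant modes.
\end{remark}

We use the following notation. The sign of $A$, taken to be $+1$ on $\ker A$, is $\sg$, and $\Lambda=|A|+1_{\{0\}}(A)$. The component of $x$ orthogonal to $\ker A$ is $x^\perp$, and $|\cdot|$ is the norm of $L^2$. Unless stated otherwise, the constants $c,C$ depend only on $A$ and $U$. Hypothesis~\ref{hyp.1} implies $\#\{i:|a_i|\leq N\}\leq CN$ for $N\geq1$, whence
\begin{equation}\label{eq.weyl}
\tr(\Pi_j\Lambda^{-1})\leq C,\qquad \tr(P_j\Lambda^{-1})+|c_j|\leq Cj,\qquad \tr\Lambda^{-2}\leq C .
\end{equation}

\section{Barannikov's complex of the action}\label{se.barann}

\subsection{Functions which are quadratic at infinity}\label{se.finite}

A function $g$ on $X_j$ is called \emph{admissible} if $g-q$ is bounded together with all its derivatives. Its critical set is compact and $|\nabla g|\to\infty$ at infinity. Put $g^\lambda=\{g<\lambda\}$. For $b$ large, the groups $H_p(g^\lambda,g^{-b};\R)$, $\lambda>-b$, form a persistence module, equal to $H_{p-n_j}(\T^r;\R)$ for $\lambda$ large. Its finite bars define the numbers $\ell_k^{(p)}(g)$. The stability theorem \cite{CSGO} gives
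\begin{equation}\label{eq.stab}
|\ell_k^{(p)}(g)-\ell_k^{(p)}(g')|\leq2\|g-g'\|_\infty .
\end{equation}
A Morse function is \emph{excellent} if its critical values are distinct. Every admissible function is a uniform limit of excellent admissible ones.

Let $g$ be excellent and admissible, and let $\partial\gamma'=\sum\mathsf n(\gamma',\gamma)\gamma$ be its Morse complex for a Morse--Smale pseudo-gradient. Barannikov's theorem \cite{Bar} is the following. One can add to each generator a combination of critical points of the same index and of lower value, in such a way that the differential becomes $\partial_{\mathcal B}\gamma'=\kappa\gamma$ on disjoint pairs $(\gamma',\gamma)$, and vanishes on the other generators. The finite bars are the intervals with ends $g(\gamma)$ and $g(\gamma')$.

The pairs and the numbers $|\kappa|$ are determined by the homology of the pairs of sublevel sets and by the integral generators attached to the critical points; see \cite[Section~2.3]{LNV1} and \cite{PuTe}. We use two consequences. Adding a non degenerate quadratic form in new variables only shifts the degrees. Moreover these data are constant along a smooth path of excellent admissible functions which is continuous for the uniform norm and whose critical points stay in a compact set. Indeed, for close parameters, the inclusions of sublevel sets between regular levels induce isomorphisms in integral homology.

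\subsection{Approximation in finite dimension}

Hypothesis~\ref{hyp.2} is assumed in the rest of this section. Since $\Lambda^{-1}$ is compact,
\begin{equation}\label{eq.strong}
\text{if bounded symmetric operators $M_n\to M$ strongly, then $\|\Lambda^{-1}(M_n-M)\|\to0$.}
\end{equation}
The operators $L_\gamma=\Lambda^{-1}(A+M_\gamma)$ are bounded and invertible on $L^2$. The critical points are smooth by elliptic regularity. They form a compact set because $\partial_\xi U$ is bounded, and they are isolated by \eqref{eq.strong} and the invertibility of $L_\gamma$. Hence $\mathcal U$ is finite.

The manifolds $X_j$ miss the critical points in general, which would spoil the exponent in \eqref{eq.main}. We therefore bend them. Fix $j_*$ such that the points $P_{j_*}\gamma$ are distinct. Fix functions $\chi_\gamma\in C_c^\infty(X_{j_*})$ with disjoint supports, $\chi_\gamma$ being equal to $1$ near $P_{j_*}\gamma$. For $j_0\geq j_*$ put
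\[
\sigma(x)=\sum_{\gamma\in\mathcal U}\chi_\gamma(P_{j_*}x)\,(1-P_{j_0})\gamma,\qquad
\varepsilon(j_0)=\max_\gamma|\Lambda(1-P_{j_0})\gamma| ,
\]
so that $\varepsilon(j_0)\to0$ as $j_0\to\infty$. For $j\geq j_0$ and $\tau\in[0,1]$ define
\begin{equation}\label{eq.vj}
v_j^\tau(x)=V\big(P_jx+\tau\sigma(x)\big)+\tau\langle A\sigma(x),P_jx\rangle+\tau^2q(\sigma(x)).
\end{equation}
On $X_j$ we have $(q+v_j^\tau)(x)=f(x+\tau\sigma(x))$. Uniformly in $j$, $j_0$ and $\tau$,
\begin{equation}\label{eq.growth}
|\nabla v_j^\tau|\leq C+C\varepsilon(j_0)|x^\perp|,\qquad \|\Hess v_j^\tau\|\leq C(1+|x^\perp|).
\end{equation}
For $j=j_0$ the middle term of \eqref{eq.vj} vanishes, and $q+v_{j_0}^\tau$ is admissible.

\begin{lemma}\label{le.crit}
Let $j_0$ be large, $j>j_0$ and $\theta,\tau\in[0,1]$. Consider on $X_j$ the function $g=q+v$, where $v=(1-\theta)v_{j-1}^\tau+\theta v_j^\tau$. It is an excellent Morse function, with one critical point near each $\gamma\in\mathcal U$ and no other. These points and their values tend to $\gamma$ and $f(\gamma)$ as $j_0\to\infty$, uniformly in the other parameters. Moreover
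\begin{equation}\label{eq.coerc}
|\Lambda^{-1}\nabla g(x)|\geq c\,\dist(x,\mathrm{Crit}\,g).
\end{equation}
For $\tau=1$ the critical points are exactly the $P_{j_0}\gamma$, and their values are exactly the $f(\gamma)$.
\end{lemma}

\begin{proof}
Define $G(x)=\Lambda^{-1}(Ax+\nabla v(x))$ on all of $X$. Its zeros lie in $X_j$. Let $G_n$ correspond to any sequence of parameters with $j_0\to\infty$. We note three facts.

(i) If $x_n\to x$, then $G_n(x_n)\to\Lambda^{-1}(Ax+\nabla V(x))$.

(ii) If $x_n\to\gamma\in\mathcal U$, then $dG_n(x_n)\to L_\gamma$ in norm. Indeed $\sigma$ is constant near $x_n$. Thus $\Hess v(x_n)$ is a convex combination of two operators $PMP$, where $P\to1$ strongly and the multiplier $M$ converges boundedly and in measure to $M_\gamma$. Then \eqref{eq.strong} applies.

(iii) By \eqref{eq.growth}, $|G_n(x)|\geq\frac12|x^\perp|-C$ for $n$ large. If $G_n(x_n)\to0$, the sequence $(x_n)$ is therefore bounded. It is relatively compact, because $\sg x_n^\perp=G_n(x_n)-\Lambda^{-1}\nabla v(x_n)$.

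By (ii) there is $\delta>0$ such that, for $j_0$ large, $\|dG-L_\gamma\|\leq\frac12\|L_\gamma^{-1}\|^{-1}$ on the ball $B(\gamma,\delta)$. By (i), $G(\gamma)\to0$. Hence $G$ has a unique zero in this ball, this zero is non degenerate and tends to $\gamma$, and \eqref{eq.coerc} holds in the ball. By (i) and (iii), $|G(x)|\geq c(1+|x^\perp|)$ outside these balls. This proves \eqref{eq.coerc}. At a critical point $q(x)=-\frac12\langle\nabla v(x),x^\perp\rangle$, so that the critical values converge.

Finally let $\tau=1$ and $x=P_{j_0}\gamma$. Near $x$ we have $\sigma=(1-P_{j_0})\gamma$. For every $l\geq j_0$ it follows that
\[
\nabla v_l^1(x)=P_l(-A\gamma+A\sigma)=-Ax,\qquad q(x)+v_l^1(x)=f(\gamma).\qedhere
\]
\end{proof}

\begin{proposition}\label{pr.barann}
For $j_0$ large, $f_{j_0}$ and $g_{j_0}=(q+v_{j_0}^1)|_{X_{j_0}}$ are excellent admissible functions with the same pairs and the same numbers $|\kappa|$. These data, and the indices lowered by $n_{j_0}$, do not depend on $j_0$.
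\end{proposition}

\begin{proof}
Use Lemma~\ref{le.crit} and the end of Subsection~\ref{se.finite}. The path $\tau=0$, $\theta\in[0,1]$ joins a stabilization of $f_{j-1}$ to $f_j$. The path $j=j_0+1$, $\theta=0$, $\tau\in[0,1]$ joins stabilizations of $f_{j_0}$ and $g_{j_0}$. Both consist of admissible functions.
\end{proof}

\subsection{The renormalized determinant}

\begin{lemma}\label{le.theta}
For $j$ large, $|\Theta_j(\gamma)-\Theta_{j-1}(\gamma)|\leq Cj2^{-j}$. In particular the limit \eqref{eq.theta} exists.
\end{lemma}

\begin{proof}
On the range of $P_j$ set $T=A+M^\theta$, with $M^\theta=(1-\theta)P_{j-1}M_\gamma P_{j-1}+\theta P_jM_\gamma P_j$. By \eqref{eq.strong}, $T$ is uniformly invertible for $j$ large. Since $\varphi'(t)=|t|^{-1}$,
\[
\Theta_j-\Theta_{j-1}=\int_0^1\tr\big[|T|^{-1}(\Pi_jM_\gamma P_j+P_{j-1}M_\gamma\Pi_j)\big]d\theta-\tr\big[|A|^{-1}\Pi_jM_\gamma\big].
\]
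It is thus enough to bound the trace norm of $(|T|^{-1}-|A|^{-1})\Pi_j$. We use $|T|^{-1}=\frac1\pi\int_\R(T^2+z^2)^{-1}dz$ and the identity
\begin{multline*}
\big[(T^2+z^2)^{-1}-(A^2+z^2)^{-1}\big]\Pi_j\\
=-(T^2+z^2)^{-1}M^\theta(A-iz)^{-1}\Pi_j-(T+iz)^{-1}M^\theta(A^2+z^2)^{-1}\Pi_j .
\end{multline*}
The eigenvalues of $T$ are within a bounded distance of those of $A$ and stay away from $0$. Hence $\tr(T^2+z^2)^{-1}\leq C(1+|z|)^{-1}$. As $\Pi_j$ has rank at most $C2^j$, the right-hand side has trace norm at most
\[
\frac{C}{(1+|z|)(2^j+|z|)}+\frac{C2^{j/2}}{(1+|z|)^{1/2}(2^j+|z|)^2},
\]
whose integral is $O(j2^{-j})$.
\end{proof}

\section{Witten complex on semi-infinite forms}

Only Hypothesis~\ref{hyp.1} is used in this section.

\subsection{Functional analysis}

We work first on $X_j$, with constants independent of $j$. For a form $\psi$ in the domain of $D_0$ and a function $F$, write $\langle F\rangle_\psi=\int F|\psi|^2$. Let $Y$ and $u$ be vector fields which grow at most linearly, as well as their divergences. Set
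\[
\mathcal E_Y(\psi)=\sum_i\|(h\partial_i+Y_i)\psi\|^2=h^2\|\nabla\psi\|^2+\langle|Y|^2-h\dv Y\rangle_\psi .
\]
An integration by parts gives $\langle2u\cdot Y-h\dv u\rangle_\psi=2\,\mathrm{Re}\sum_i\langle u_i\psi,(h\partial_i+Y_i)\psi\rangle$. Therefore
\begin{equation}\label{eq.ipp}
\big|\langle2u\cdot Y-h\dv u\rangle_\psi\big|\leq2\langle|u|^2\rangle_\psi^{1/2}\,\mathcal E_Y(\psi)^{1/2}.
\end{equation}
On a flat manifold $\Delta_{S,h}=-h^2\nabla^2+|\nabla S|^2+h\mathcal R$. The eigenvalues of the matrix $\mathcal R(x)$ are the sums $\sum\pm t_i$, where the $t_i$ are the eigenvalues of $T=\Hess S(x)$. Taking $Y=\sg\nabla S$ we obtain
\begin{equation}\label{eq.bochner}
\mathcal E_{\sg\nabla S}(\psi)\leq\|(d_{S,h}+d_{S,h}^*)\psi\|^2+h\big\langle\tr|T|-\tr(\sg T)\big\rangle_\psi .
\end{equation}
For $S=q$ this reads $\mathcal E_{|A|x}(\psi)\leq\|D_0\psi\|^2$. Then \eqref{eq.ipp} with $u=\Lambda^{-1}x^\perp$, together with \eqref{eq.weyl}, gives
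\begin{equation}\label{eq.moment}
\langle|x^\perp|^2\rangle_\psi\leq C\big(\|D_0\psi\|^2+hj\|\psi\|^2\big).
\end{equation}

For a smooth function $F$ put $Q_F=d_{q+F,h}$ and $D_F=Q_F+Q_F^*$. The difference $D_F-D_0$ is a symmetric matrix of pointwise norm $|\nabla F|$. By \eqref{eq.moment} and the Kato--Rellich theorem, there is $\varepsilon_0>0$ with the following property. If $|\nabla F|-\varepsilon_0|x^\perp|$ is bounded above, then $D_F$ is self-adjoint on the domain of $D_0$ and has a compact resolvent. All the potentials below are of this kind. Let $\lambda_k^{(p)}[F]$ be the $k$-th non zero eigenvalue of $Q_F^*Q_F$ in degree $n_j+p$, and
\[
\LL[F]=\log\min\big(\lambda_k^{(p)}[F],h\big).
\]
The estimates on $\LL$ will be uniform in $p$ and $k$, which are omitted from the notation.

\begin{lemma}\label{le.compare}
\begin{enumerate}
\item If $F$ depends only on $P_{j-1}x$, then $\LL[F]$ has the same value on $X_{j-1}$ and on $X_j$. For $F=V_{j-1}$ it also has the same value on $\mathcal H$.
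\item $|\LL[F]-\LL[F']|\leq4\|F-F'\|_\infty/h$. If $F$ is bounded, the kernel of $D_F^2$ in degree $n_j+p$ has dimension $\binom rp$.
\item Let $\Phi$ be a volume preserving diffeomorphism of $X_j$ such that $(d\Phi)^{\pm1}-1$ has trace norm at most $\varepsilon$ everywhere. If $q+F'=(q+F)\circ\Phi$, then $|\LL[F]-\LL[F']|\leq4\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
For 1, the variables separate, and the free Laplacian of the additional variables has a simple kernel and no other eigenvalue below $2^jh$.

For 2 and 3 we argue as in \cite{Dod}. The min-max principle gives
\[
\lambda_k^{(p)}[F]^{1/2}=\inf_E\ \sup_{\psi\in E\setminus\{0\}}\frac{\|Q_F\psi\|}{\dist(\psi,\ker Q_F)},
\]
where $E$ ranges over the $k$-dimensional subspaces of $\mathrm{Dom}\,Q_F/\ker Q_F$ in degree $n_j+p$. Suppose that $Q_{F'}=BQ_FB^{-1}$, where $B$ preserves the degree and $\|B^{\pm1}\|\leq e^{a}$. Then the cohomologies are isomorphic and the eigenvalues change by a factor at most $e^{4a}$. Take $B=e^{(F-F')/h}$ for 2, and recall that the kernel of $D_0$ consists of the harmonic forms on $\T^r$. Take $B=\Phi^*$ for 3: the exterior powers of $1+K$ have norm at most $e^{\tr|K|}$.
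\end{proof}

The next lemma replaces the uniform norm by mean values in states of low energy.

\begin{lemma}\label{le.var}
Let $F_\theta=F_0+\theta W$, $\theta\in[0,1]$, where $W$ grows at most linearly. Suppose that $|\langle W\rangle_\psi|\leq\delta$ for every $\theta$ and every normalized eigenform $\psi$ of $D_{F_\theta}^2$ with eigenvalue at most $h$. Then $|\LL[F_1]-\LL[F_0]|\leq4\delta/h$.
\end{lemma}

\begin{proof}
The operators $D_{F_\theta}$ form an analytic family of type (A) with compact resolvent \cite[Chapter~VII]{Kat}. Locally in $\theta$, we may restrict $Q=Q_{F_\theta}$ to a finite dimensional spectral subspace of $D_{F_\theta}^2$, which depends analytically on $\theta$. The eigenvalues of $Q^*Q$ in a given degree then form analytic branches $\lambda(\theta)$, with analytic normalized eigenforms $\eta(\theta)$.

Where $\lambda>0$, put $\omega=\lambda^{-1/2}Q\eta$. Then $Q^*\omega=\lambda^{1/2}\eta$, and both $\eta$ and $\omega$ are normalized eigenforms of $D_{F_\theta}^2$ with eigenvalue $\lambda$. Since $\partial_\theta Q=dW\wedge{}=h^{-1}[Q,W]$,
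\[
\partial_\theta\lambda=2\lambda^{1/2}\,\mathrm{Re}\langle\omega,dW\wedge\eta\rangle=\frac{2\lambda}h\big(\langle W\rangle_\eta-\langle W\rangle_\omega\big).
\]
Hence $|\partial_\theta\log\lambda|\leq4\delta/h$ wherever $0<\lambda\leq h$. In particular a branch which vanishes somewhere vanishes identically. The ordered non zero eigenvalues, truncated at $h$, satisfy the same Lipschitz bound.
\end{proof}

\subsection{One shell of frequencies}

We say that a function on $X_j$ is \emph{centered} if, for every value of $P_{j-1}x$, its mean in the variables $\Pi_jx$ vanishes, for the Gaussian measure of covariance $\frac h2|A|^{-1}$. The following representation by the Ornstein--Uhlenbeck semigroup is classical in Gaussian analysis.

\begin{lemma}\label{le.shell}
Let $W$ be smooth and centered, with $\Pi_j\nabla W$ bounded and Lipschitz. There is a vector field $u$, with values in the $j$-th shell, such that
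\[
W=2u\cdot|A|x-h\dv u,\qquad |u(x)|\leq2^{-j}\sup_{s\geq0}\mathbb E\,|\Pi_j\nabla W(x_s)| .
\]
Here $x_s=P_{j-1}x+e^{-2s|A|}\Pi_jx+\zeta_s$, where $\zeta_s$ is a Gaussian vector of the shell and $\mathbb E|\zeta_s|^2\leq Ch$.
\end{lemma}

\begin{proof}
Let $\mathcal L=h\nabla^2-2|A|x\cdot\nabla$ act in the shell variables. Mehler's formula reads $e^{s\mathcal L}W(x)=\mathbb EW(x_s)$, where $\zeta_s$ has covariance $\frac h2|A|^{-1}(1-e^{-4s|A|})$. The bound on $\zeta_s$ follows from \eqref{eq.weyl}. As $W$ is centered, $W_*=\int_0^\infty e^{s\mathcal L}W\,ds$ solves $-\mathcal LW_*=W$. Take
\[
u=\Pi_j\nabla W_*=\int_0^\infty e^{-2s|A|}\,\mathbb E\big[\Pi_j\nabla W(x_s)\big]ds,
\]
and use $2|A|\geq2^j$ on the shell.
\end{proof}

Set $W_j=V_j-V_{j-1}$. The Gaussian mean of $e^{im\cdot\Pi_jx(t)}$ is $e^{-\frac h2(c_j-c_{j-1})m\cdot m}$, so that $W_j$ is centered. By \eqref{eq.weyl}, the multiplier which defines $U_j$ is at most $e^{C\sqrt h\,j}$. Hence
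\[
|\nabla V_j|\leq K_j:=Ce^{C\sqrt h\,j},
\]
and $K_j\leq C2^{j/8}$ for $h$ small. Let $j_h$ be the least integer such that $2^{j_h}\geq h^{-16}$. For $j\leq j_h$ we have $K_j\leq C$, and a Taylor expansion of the multiplier gives
\begin{equation}\label{eq.wick}
U_j=U-\tfrac h2\tr(c_j\partial_\xi^2U)+O(h^2j^2),
\end{equation}
uniformly with all the derivatives in $\xi$. Put $\cN=(1+D_0^2)^{1/2}$.

\begin{lemma}\label{le.Wj}
On $\mathcal H$ one has $\|W_j\psi\|\leq3K_j2^{-j/2}\|\cN\psi\|$, and $|W_j|\leq3K_j2^{-j/2}\cN$ in the sense of quadratic forms.
\end{lemma}

\begin{proof}
By density we may take $\psi$ on some $X_l$, $l\geq j$. Lemma~\ref{le.shell} gives a field $u$ with $|u|\leq2^{-j}K_j$ and
\[
2(W_ju)\cdot|A|x-h\dv(W_ju)=W_j^2-h\,u\cdot\Pi_j\nabla V_j .
\]
Apply \eqref{eq.ipp} to the field $W_ju$, with $Y=|A|x$:
\[
\|W_j\psi\|^2\leq h2^{-j}K_j^2\|\psi\|^2+2\cdot2^{-j}K_j\|W_j\psi\|\,\|D_0\psi\| .
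\]
This implies the first inequality. The second follows because the square root is operator monotone.
\end{proof}

\subsection{Removing the cutoff}

\begin{proof}[Proof of Theorem~\ref{th.exist}]
The operator $B_j=D_j-D_0$ is symmetric and $\|B_j\|\leq K_j$. The identity $h\,dW_j\wedge{}=[Q_0,W_j]$ and Lemma~\ref{le.Wj} give
\[
\|\cN^{-1}(B_j-B_{j-1})\cN^{-1}\|\leq Ch^{-1}K_j2^{-j/2}.
\]
Interpolating with $\|B_j-B_{j-1}\|\leq2K_j$, we get
\begin{equation}\label{eq.interp}
\|\cN^{-1/2}(B_j-B_{j-1})\cN^{-1/2}\|\leq Ch^{-1/2}2^{-j/8}.
\end{equation}
The sum of the right-hand sides over $j>j_h$ is $O(h^{3/2})$, while $\|B_{j_h}\|\leq C$.

We now proceed as for Dirac operators with form bounded potentials \cite{Nen}. For $z$ real with $|z|\geq1$, put $R=|D_0+iz|^{-1/2}$. Then $\|R\|\leq|z|^{-1/2}$ and $\|\cN^{1/2}R\|\leq1$, and the operator $\mathcal O=(D_0+iz)R^2$ is unitary. Let $B=(1-\theta)B_{j-1}+\theta B_j$ with $j>j_h$ and $\theta\in[0,1]$. We have $\|RBR\|\leq C|z|^{-1}+Ch^{3/2}$. This is at most $\frac12$ once $|z|$ is fixed large enough and $h$ is small, and then
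\begin{equation}\label{eq.resolv}
(D_0+B+iz)^{-1}=R\,(\mathcal O+RBR)^{-1}R .
\end{equation}
By \eqref{eq.interp}, $RB_jR$ converges in norm. The resolvents $(D_j\pm iz)^{-1}$ therefore converge in norm to compact operators with dense range. These are the resolvents of a self-adjoint operator $D$ \cite[Theorem~VIII.22]{ReSi}.

The operators $D_j^2$ preserve the degree, and so does $D^2$. If $E$ is not an eigenvalue of $D^2$, then $1_{[0,E]}(D_j^2)$ and $D_j1_{[0,E]}(D_j^2)$ converge in norm. So does the part $Q_j1_{[0,E]}(D_j^2)$ of degree one. This defines $Q$, with $D=Q+Q^*$ and $Q^2=0$.

It remains to see that no positive eigenvalue tends to zero as $j\to\infty$. If $\psi$ is a normalized eigenform of $(D_0+B)^2$ with eigenvalue at most $h$, then \eqref{eq.resolv} gives
\[
\|\cN^{1/2}\psi\|\leq2\|(D_0+B+iz)\psi\|\leq C .
\]
By Lemma~\ref{le.Wj}, $|\langle W_j\rangle_\psi|\leq C2^{-3j/8}$. Lemmas~\ref{le.var} and \ref{le.compare} now give $|\LL[V_j]-\LL[V_{j-1}]|\leq Ch^{-1}2^{-3j/8}$ for $j>j_h$. Hence $\LL[V_j]$ converges to a finite limit. The kernel of $D^2$ thus has the same dimension as that of $D_j^2$ in each degree, namely $\binom rp$.
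\end{proof}

Write $\LL_\infty=\log\min(\lambda_k^{(p)}(h),h)$. Summing the last estimate over $j>j_h$, we have also proved that
\begin{equation}\label{eq.UV}
\big|\LL_\infty-\LL[V_{j_h}]\big|\leq Ch .
\end{equation}

\section{Computation of the small eigenvalues}

\subsection{The case of finite dimension}

We need the formula of \cite{LNV1} on a non compact manifold, for a potential which depends on $h$, and without assuming that the bars have distinct lengths. We derive it by integration over the unstable manifolds, a method which goes back to \cite{HeSj,BiZh}. In this subsection $j$ is fixed, degrees are not shifted, and the constants may depend on $j$ and $g$.

\begin{proposition}\label{pr.finite}
Let $g$ be an excellent admissible function on $X_j$. Let $g_h=g+hw+O(h^2)$, where $w$ and the remainder are bounded with all their derivatives. At a critical point of $g$ put $\Theta_g(\gamma)=\tr\varphi(\Hess g(\gamma))+4w(\gamma)$. There is $c>0$ such that, for $h$ small, the eigenvalues in $(0,ch]$ of $d_{g_h,h}^*d_{g_h,h}$ on $p$-forms are the numbers
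\[
\kappa^2\,\frac h\pi\;e^{\frac{\Theta_g(\gamma)-\Theta_g(\gamma')}2}\;e^{-2\frac{g(\gamma')-g(\gamma)}h}\,(1+o(1)),
\]
one for each pair $\partial_{\mathcal B}\gamma'=\kappa\gamma$ with $\gamma$ of index $p$.
\end{proposition}

\begin{proof}
Let $d=\dim X_j$. The harmonic approximation \cite{Sim,CFKS} applies, because $|\nabla g|\to\infty$ and the Hessian is bounded. For some $c>0$, the spectral subspace $\mathcal F^{(p)}$ of $\Delta^{(p)}_{g_h,h}$ for $[0,ch]$ has an orthonormal basis $(\phi_\gamma)$ indexed by the critical points of index $p$. Up to $o(1)$ in $L^2$, $\phi_\gamma$ equals
\[
\prod_{i=1}^d\Big(\frac{|t_i|}{\pi h}\Big)^{1/4}e^{-|t_i|y_i^2/2h}\;dy_1\wedge\dots\wedge dy_p .
\]
Here the orthonormal coordinates $y$ are centered at $\gamma$ and diagonalize the Hessian, whose negative eigenvalues are $t_1,\dots,t_p$.

For an eigenform $\phi\in\mathcal F^{(p)}$, Kato's inequality gives $-h\nabla^2|\phi|\leq C|\phi|$. Hence $\|\phi\|_\infty\leq Ch^{-d/4}\|\phi\|$ on $\mathcal F^{(p)}$. Rescale by $\sqrt h$ around a critical point. By elliptic regularity, $h^{d/4}\phi_\gamma$ then converges locally uniformly, to the Gaussian above if this point is $\gamma$, and to zero otherwise.

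Choose a Morse--Smale pseudo-gradient which equals $-\nabla g$ outside a compact set and is standard in Morse charts. We may assume that the unstable manifold $\mathcal C_\gamma$ is tangent at $\gamma$ to the negative eigenspace of the Hessian, and we orient it by $dy_1\wedge\dots\wedge dy_p$. For every $b$, the set $\mathcal C_\gamma\cap\{g\geq-b\}$ is relatively compact, since $|\nabla g|$ is bounded below at infinity. By Laudenbach's appendix to \cite{BiZh}, it has finite volume, and the formula
\[
\int_{\mathcal C_{\gamma'}}d\eta=\sum_\gamma\mathsf n(\gamma',\gamma)\int_{\mathcal C_\gamma}\eta
\]
holds for smooth forms $\eta$ supported in $\{g\geq-b\}$. Only a compact part of $X_j$ is involved in these statements.

Let $\vartheta$ be a smooth function, equal to $0$ on $(-\infty,-b]$ and to $1$ on $[1-b,\infty)$, and define
\[
(I\phi)_\gamma=\int_{\mathcal C_\gamma}\vartheta(g)\,e^{(g_h-g_h(\gamma))/h}\,\phi .
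\]
Let $L$ be larger than all the differences of critical values. If $b$ is large enough, Stokes' formula gives, for $\phi\in\mathcal F^{(p)}$,
\[
(I\,d_{g_h,h}\phi)_{\gamma'}=h\sum_\gamma\mathsf n(\gamma',\gamma)\,e^{-(g_h(\gamma')-g_h(\gamma))/h}(I\phi)_\gamma+O(e^{-2L/h})\|\phi\| .
\]
On $\mathcal C_\gamma$ the function $g$ has a non degenerate maximum at $\gamma$. By dominated convergence, the matrix of $I$ on $\mathcal F^{(p)}$ is
\[
(\pi h)^{\frac p2-\frac d4}\;\mathrm{diag}\big(e^{\frac14\tr\varphi(\Hess g(\gamma))}\big)\,(1+o(1)).
\]
Put $Z=\mathrm{diag}\big(e^{-\frac14\Theta_g(\gamma)-g(\gamma)/h}\big)$. The matrix of $d_{g_h,h}:\mathcal F^{(p)}\to\mathcal F^{(p+1)}$ is consequently
\begin{equation}\label{eq.matrix}
\sqrt{h/\pi}\;(1+o(1))\;Z\,\mathsf n\,Z^{-1}\;(1+o(1))+O(e^{-L/h}),
\end{equation}
where the two factors $1+o(1)$ are square matrices.

Barannikov's theorem reads $\mathsf n=\mathsf T^{-1}\mathsf n_{\mathcal B}\mathsf T$. The matrix $\mathsf n_{\mathcal B}$ has the entry $\kappa$ at each pair $(\gamma',\gamma)$ and zeros elsewhere. The matrix $\mathsf T$ has a unit diagonal, and an off-diagonal entry $\mathsf T_{\gamma\gamma''}$ vanishes unless $g(\gamma)>g(\gamma'')$. Hence $Z\mathsf TZ^{-1}=1+o(1)$, and $\mathsf n$ may be replaced by $\mathsf n_{\mathcal B}$ in \eqref{eq.matrix}.

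Multiplying a matrix by $1+o(1)$ on either side multiplies each singular value by $1+o(1)$. This gives the announced eigenvalues, and shows that the other singular values are $O(e^{-L/h})$. They are in fact zero. Indeed the complex $\mathcal F$ and the Morse complex have the same dimensions and, by Lemma~\ref{le.compare}, the same Betti numbers. Their differentials therefore have the same ranks.
\end{proof}

\subsection{Proof of Theorem~\ref{th.arrh}}

Fix $j_0$ and let $j_0<j\leq j_h$. The potential $F=(1-\theta)V_{j-1}+\theta V_j$ satisfies $|\nabla F|\leq C$. A normalized eigenform $\psi$ of $D_F^2$ with eigenvalue at most $h$ thus satisfies $\|\cN\psi\|\leq C$, and Lemma~\ref{le.Wj} gives $|\langle W_j\rangle_\psi|\leq C2^{-j/2}$. We apply Lemma~\ref{le.var}, sum over $j$ and use \eqref{eq.UV}:
\begin{equation}\label{eq.rough}
h\,\big|\LL_\infty-\LL[V_{j_0}]\big|\leq C2^{-j_0/2}+Ch^2 .
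\end{equation}

By \eqref{eq.wick}, $q+V_{j_0}$ converges uniformly to $f_{j_0}$ on $X_{j_0}$ as $h\to0$. For an excellent admissible function $g$ on $X_{j_0}$, Proposition~\ref{pr.finite} gives $-\frac h2\LL[g-q]\to\ell_k^{(p+n_{j_0})}(g)$, uniformly in $p$ and $k$. Let $g$ tend uniformly to $f_{j_0}$. By \eqref{eq.stab} and Lemma~\ref{le.compare},
\[
\lim_{h\to0}-\tfrac h2\LL[V_{j_0}]=\ell_k^{(p+n_{j_0})}(f_{j_0}),
\]
again uniformly. By \eqref{eq.rough}, the upper and lower limits of $-\frac h2\LL_\infty$ lie within $C2^{-j_0/2}$ of this number, for every $j_0$. Both limits of the theorem therefore exist and coincide. Truncating at $1$ rather than at $h$ changes $h\LL_\infty$ by at most $h|\log h|$. \qed

\subsection{An accurate estimate on one shell}

From now on Hypothesis~\ref{hyp.2} holds, $j_0$ is large, and $h$ is so small that $j_h>j_0$. The constants do not depend on $j_0$. For $j_0\leq j\leq j_h$, the Wick ordered version of $v_j^1$ is
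\[
\tilde V_j(x)=\int_\Sigma U_j\big(t,P_jx+\sigma(x)\big)dt+\langle A\sigma(x),P_jx\rangle+q(\sigma(x)).
\]
By \eqref{eq.wick} it satisfies the bounds \eqref{eq.growth}, and $|\nabla(\tilde V_j-v_j^1)|\leq Chj$. Since $\sigma$ depends only on $P_{j_*}x$, the difference $W=\tilde V_j-\tilde V_{j-1}$ is centered when $j>j_0$. The following lemma gains a factor $h$ over the previous subsection.

\begin{lemma}\label{le.fine}
For $j_0<j\leq j_h$ one has $|\LL[\tilde V_j]-\LL[\tilde V_{j-1}]|\leq Cj2^{-j}$.
\end{lemma}

\begin{proof}
On $X_j$ put $F=\tilde V_{j-1}+\theta W$, $S=q+F$ and $Y=\sg\nabla S$. Let $\psi$ be a normalized eigenform of $D_F^2$ with eigenvalue at most $h$. By Lemma~\ref{le.var} it suffices to prove that $|\langle W\rangle_\psi|\leq Chj2^{-j}$.

\emph{Step 1: the energy.} We have $\|D_0\psi\|\leq1+\langle|\nabla F|^2\rangle_\psi^{1/2}$. As $\varepsilon(j_0)$ is small and $hj\leq C$, the bounds \eqref{eq.growth} and \eqref{eq.moment} give $\langle|x^\perp|^2\rangle_\psi\leq C$. Write $T=\Hess S=\sg\Lambda+M$, where $\|M\|\leq C(1+|x^\perp|)$. By the Cauchy--Schwarz inequality for the trace,
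\[
\tr|T|\leq\tfrac12\tr\big(\Lambda+\Lambda^{-1}T^2\big)=\tr(\sg T)+\tfrac12\tr(\Lambda^{-1}M^2).
\]
With \eqref{eq.bochner} and \eqref{eq.weyl} this yields
\begin{equation}\label{eq.energy}
\mathcal E_Y(\psi)\leq Chj .
\end{equation}

\emph{Step 2: localization.} Apply \eqref{eq.ipp} with $u=\Lambda^{-2}Y$. We have $u\cdot Y=|\Lambda^{-1}\nabla S|^2$ and $|u|\leq C|\Lambda^{-1}\nabla S|$, while
\[
|\dv u|=|\tr(\Lambda^{-2}\sg T)|\leq C(j+|x^\perp|).
\]
Hence $\langle|\Lambda^{-1}\nabla S|^2\rangle_\psi\leq Chj$. The gradient of $S$ differs by $O(hj)$ from that of the function $g$ of Lemma~\ref{le.crit} with $\tau=1$. Let $\rho(x)$ be the distance from $x$ to the set $\{P_{j_0}\gamma:\gamma\in\mathcal U\}$. By \eqref{eq.coerc},
\begin{equation}\label{eq.local}
\langle\rho^2\rangle_\psi\leq Chj .
\end{equation}

\emph{Step 3: the shell.} The field
\[
\Pi_j\nabla W(x)=\Pi_j\big[\partial_\xi U_j(t,x+\sigma(x))+A\sigma(x)\big]
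\]
is bounded and Lipschitz, uniformly in all the parameters. At $x=P_{j_0}\gamma$ we have $x+\sigma(x)=\gamma$ and $\Pi_jA\sigma(x)=\Pi_jA\gamma$. Its value there is $\Pi_j[\partial_\xi U_j-\partial_\xi U](t,\gamma)=O(hj)$. Therefore
\[
|\Pi_j\nabla W|\leq C(\rho+hj).
\]
Let $u$ now be the field given by Lemma~\ref{le.shell}. The points $P_{j_0}\gamma$ have no component in the $j$-th shell, so that $\rho(x_s)\leq\rho(x)+|\zeta_s|$. It follows that
\[
|u|\leq C2^{-j}\big(\rho+\sqrt{hj}\big).
\]
Since $\Pi_jY=|A|\Pi_jx+\theta\,\sg\Pi_j\nabla W$, we can write
\[
W=(2u\cdot Y-h\dv u)-2\theta\,u\cdot\sg\Pi_j\nabla W .
\]
By \eqref{eq.ipp}, \eqref{eq.energy} and \eqref{eq.local}, the mean value of the first term is $O(hj2^{-j})$. By \eqref{eq.local}, so is that of the second.
\end{proof}

\subsection{End of the proof of Theorem~\ref{th.main}}

Consider on $X_{j_h}$ the map $\Phi(x)=x+P_{j_h}\sigma(x)$. The field $\sigma$ depends only on $P_{j_*}x$ and takes its values in the kernel of $P_{j_0}$. Thus $\Phi$ is a volume preserving diffeomorphism, and $d\Phi=1+K$ with $K^2=0$. The trace norm of $K$ is at most $C\varepsilon(j_0)$, since its rank is at most $\#\,\mathcal U$. Moreover the critical points are smooth, so that $|\Lambda(1-P_{j_h})\gamma|=O(h^2)$, and
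\[
\big\|(q+V_{j_h})\circ\Phi-(q+\tilde V_{j_h})\big\|_\infty\leq Ch^2 .
\]
Lemma~\ref{le.compare} gives $|\LL[V_{j_h}]-\LL[\tilde V_{j_h}]|\leq C\varepsilon(j_0)+Ch$. We add \eqref{eq.UV} and the estimates of Lemma~\ref{le.fine}, and obtain
\begin{equation}\label{eq.final}
\big|\LL_\infty-\LL[\tilde V_{j_0}]\big|\leq C\big(\varepsilon(j_0)+j_02^{-j_0}+h\big).
\end{equation}

Now fix $j_0$. By \eqref{eq.wick}, $q+\tilde V_{j_0}=g_{j_0}+hw+O(h^2)$ on $X_{j_0}$, and Proposition~\ref{pr.finite} applies. By Lemma~\ref{le.crit}, the critical points of $g_{j_0}$ are the $P_{j_0}\gamma$ and its critical values are the $f(\gamma)$. By Proposition~\ref{pr.barann}, its Barannikov complex is that of $f$. Near $P_{j_0}\gamma$ the field $\sigma$ is constant, so the Hessian at this point is $P_{j_0}(A+M_\gamma)P_{j_0}$. Finally
\[
w(P_{j_0}\gamma)=-\tfrac12\int_\Sigma\tr\big(c_{j_0}\partial_\xi^2U(t,\gamma)\big)dt=-\tfrac14\tr\big(|A|^{-1}P_{j_0}M_\gamma P_{j_0}\big).
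\]
The number $\Theta_g$ of Proposition~\ref{pr.finite} is therefore $\Theta_{j_0}(\gamma)$, up to a constant which does not depend on $\gamma$.

Let $N_p$ be the number of pairs in $\mathcal U^{(p+1)}\times\mathcal U^{(p)}$. Let $\mu_1(h)\leq\dots\leq\mu_{N_p}(h)$ be the corresponding leading terms in \eqref{eq.main}, arranged in increasing order. Proposition~\ref{pr.finite} and \eqref{eq.final} give, for $k\leq N_p$,
\[
\limsup_{h\to0}\Big|\log\frac{\lambda_k^{(p)}(h)}{\mu_k(h)}\Big|\leq C\big(\varepsilon(j_0)+j_02^{-j_0}\big)+\max_\gamma|\Theta_{j_0}(\gamma)-\Theta(\gamma)| .
\]
The left-hand side does not depend on $j_0$, and the right-hand side tends to zero by Lemma~\ref{le.theta}. Hence $\lambda_k^{(p)}(h)=\mu_k(h)(1+o(1))$.

For $k>N_p$, the same two results, used with one fixed $j_0$, give $\lambda_k^{(p)}(h)>ch$ with $c>0$ independent of $p$ and $k$. The eigenvalues of $\Delta_{f,h}^{(p)}$ in $(0,ch]$ are thus the $\lambda_k^{(p)}$, $k\leq N_p$, and the $\lambda_k^{(p-1)}$, $k\leq N_{p-1}$. They correspond to the lower and to the upper critical points of degree $p$, respectively. The kernel has dimension $\binom rp$ by Theorem~\ref{th.exist}, and this is the number of homological points of degree $p$. The theorem is proved. \qed

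\end{document}
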